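\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\F{{\mathbb F}}\def\N{{\mathbb N}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}\def\cN{{\mathcal N}}\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}\def\cR{{\mathcal R}}\def\cS{{\mathcal S}}\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}
\def\cc{{\curvearrowright}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Cost{\operatorname{Cost}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Sym{\operatorname{Sym}}
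\newcommand\id{\operatorname{id}}

\begin{document}
\title{Simple equivalence relations of every cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every discrete probability-measure-preserving equivalence relation on a nonatomic space is contained in an ergodic one whose only normal subequivalence relations are the finite ones and those given by a partition. All cocycles of the larger relation into countable groups are coboundaries, and its cost and first $\ell^2$-Betti number can be prescribed, subject only to Gaboriau's inequality. We also give a finitely presented group with positive first $\ell^2$-Betti number whose Bernoulli shift is cocycle superrigid for countable targets.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper a {\bf relation} is a measure-preserving Borel equivalence relation with countable classes on a standard probability space $(X,\mu)$. Null sets are ignored. We write $[\cR]$ for the full group of a relation $\cR$, $\Cost(\cR)$ for its cost and $\beta_1(\cR)$ for its first $\ell^2$-Betti number \cite{Ga00,Ga02}. A relation is {\bf finite} if its classes are finite and {\bf aperiodic} if they are infinite. In the second case Gaboriau proved that
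$$1+\beta_1(\cR)\le \Cost(\cR).$$
A {\bf cocycle} into a countable group $K$ is a Borel map $c:\cR\to K$ with $c(x,y)c(y,z)=c(x,z)$. It is a {\bf coboundary} if it has the form $df(x,y):=f(x)f(y)^{-1}$ for a Borel map $f:X\to K$.

Normal subrelations were introduced by Feldman, Sutherland and Zimmer \cite{FSZ89}. By \cite[Theorem 2.1]{Bo17}, a subrelation $\cN$ of an ergodic relation $\cR$ is {\bf normal} exactly when it is the kernel of a Borel morphism from $\cR$ to a discrete Borel groupoid. If $\cN$ is also ergodic, then $\cR/\cN$ is a countable group, called a {\bf quotient} of $\cR$. Two kinds of subrelation are always normal: the finite ones, and those {\bf given by a partition}, meaning those of the form $\{(x,y)\in\cR:\ p(x)=p(y)\}$ for a Borel map $p$ with countable range. We call $\cR$ {\bf simple} if it has no proper ergodic normal subrelation, and {\bf large} if every countable group is one of its quotients.

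Bowen \cite[Theorem 1.1]{Bo17} proved that there is a simple relation without proper ergodic subrelations of finite index. His example is the Bernoulli shift of a simple group with property (T), so it has $\beta_1=0$. An earlier example without proper ergodic finite-index subrelations comes from work of Vaes \cite{Va08}. In the other direction, Bowen showed that a treeable relation of cost $>1$ is large if it has a proper ergodic free factor \cite[Theorem 1.2]{Bo17}. By work of Tucker-Drob and of Miller and Tserunyan \cite{MT17}, such a factor always exists in the ergodic case. These results leave open whether cost $>1$, or $\beta_1>0$, forces a relation to have a nontrivial quotient. Our main result shows that these invariants place no restriction on simplicity, and neither does containing a given relation.

\begin{thm}\label{thm:main}
Let $\cR$ be any relation on a nonatomic space $(X,\mu)$. Let $\beta\in[0,\infty]$ and $C\in[1,\infty]$ satisfy $1+\beta\le C$. Then there is an ergodic relation $\cS\supset\cR$ on $(X,\mu)$ such that:
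\begin{enumerate}
\item $\beta_1(\cS)=\beta$ and $\Cost(\cS)=C$;
\item every cocycle from $\cS$ into a countable group is a coboundary;
\item every normal subrelation of $\cS$, ergodic or not, is finite or is given by a partition;
\item every finite-index subrelation of $\cS$ is given by a finite partition.
\end{enumerate}
In particular, $\cS$ is simple and has no proper ergodic subrelation of finite index.
\end{thm}

The range of pairs $(\beta,C)$ cannot be enlarged, and the subrelations listed in (3) and (4) exist in every ergodic relation. When $C>1+\beta$ we use the lower bound on cost from the recent preprint \cite{OA26}, quoted as Theorem \ref{thm:OA} below. No other statement in the paper depends on that bound. In particular the case $C=1+\beta$, which already realizes every cost and every $\beta_1$, does not.

The same construction gives relations between the simple and the large ones.

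\begin{thm}\label{thm:quotients}
Let $\cR,\beta,C$ be as in Theorem \ref{thm:main} and let $Q$ be a countable group. There is an ergodic relation $\cS\supset \cR$ with $\beta_1(\cS)=\beta$ and $\Cost(\cS)=C$ whose quotients are exactly the quotient groups of $Q$.
\end{thm}

To reach $\beta_1>0$ we need a new cocycle superrigidity theorem. A group action is {\bf cocycle superrigid} if each of its cocycles into a countable group is cohomologous to a homomorphism.

\begin{thm}\label{thm:groups}
There is a finitely presented group $\Gamma$ with $\beta_1(\Gamma)=1$ such that $\Gamma\cc[0,1]^\Gamma$ is cocycle superrigid. There is also a countable simple group with these two properties. The orbit relation of its Bernoulli shift is simple and has no proper ergodic subrelation of finite index.
\end{thm}

The restriction to countable targets is essential. Peterson and Sinclair \cite{PS12} showed that superrigidity for all targets in Popa's class $\cU_{\rm fin}$ forces $\beta_1=0$. The groups we use are a variation on the group in \cite{OA26}.

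\begin{remark}
Chifan, Drimbe and Ioana \cite{CDI23} embed the product of $\cR$ with the equality relation on a nonatomic space into a relation with property (T). They leave open whether $\cR$ itself embeds in one. Theorem \ref{thm:main} does not enlarge the space, but it does not provide property (T). We also make no claim about finite extensions of $\cS$, which Vaes excludes in his examples.
\end{remark}

{\bf Organization:} \S\ref{sec:strong} introduces relations with property (2) and gives an example of cost one. \S\ref{sec:embed} embeds every relation in such an example. \S\ref{sec:amalgam} constructs amalgams over hyperfinite relations. \S\ref{sec:rigid} proves Theorem \ref{thm:groups} and supplies the examples of cost $>1$. \S\ref{sec:normal} treats normal subrelations that are not ergodic. Theorems \ref{thm:main} and \ref{thm:quotients} are proved in \S\ref{sec:proof}.

\section{Strongly simple relations}\label{sec:strong}

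\begin{defn}
An ergodic relation on a nonatomic space is {\bf strongly simple} if all of its cocycles into countable groups are coboundaries.
\end{defn}

We write $\vee$ for the relation generated, $\cR_E$ for the restriction of $\cR$ to a set $E$, and $\Delta$ for the equality relation. For a group action we write $c(g,x)=c(gx,x)$. We use Dye's theorem that all ergodic hyperfinite relations on nonatomic spaces are isomorphic, and the fact that every ergodic relation contains an ergodic hyperfinite one. The following facts are due to Gaboriau \cite{Ga00,Ga02}; see also \cite{KM04}.
\begin{itemize}
\item[(C1)] Aperiodic hyperfinite relations have cost one. The orbit relation of a free action of $G$ has first $\ell^2$-Betti number $\beta_1(G)$.
\item[(C2)] If countably many relations $\cR_i$ contain a common aperiodic relation, then $\Cost(\bigvee_i\cR_i)-1\le\sum_i(\Cost(\cR_i)-1)$.
\item[(C3)] If $\cR$ is ergodic and aperiodic, passing to $\cR_E$ divides both $\Cost-1$ and $\beta_1$ by $\mu(E)$.
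\item[(C4)] Adjoining countably many automorphisms of an aperiodic relation to that relation does not increase its cost. (Each one is needed only on a small set meeting every class.)
\end{itemize}

We need Popa's theorem \cite[Theorem 0.1]{Po07}, \cite[Theorem 4.1]{Po08} in the form stated in the introduction of \cite{BT22}.

\begin{thm}[Popa]\label{thm:popa}
Suppose $G$ is infinite with property (T), or $G=J\times\Z$ with $J$ nonamenable. Let $G\cc Y$ be any probability-measure-preserving action. Every cocycle of $G\cc Y\times[0,1]^G$ into a countable group is cohomologous to one that depends only on $(g,y)\in G\times Y$.
\end{thm}

The next lemma is standard.

\begin{lem}\label{lem:descent}
Let $G\cc Y$ preserve a probability measure, let $g\in G$ have infinite order, and let $K$ be a countable group. If $f:Y\times[0,1]^G\to K$ satisfies $f(gy,gx)=h(y)f(y,x)h'(y)$ for some $h,h':Y\to K$, then $f$ depends only on $y$.
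\end{lem}

\begin{proof}
The set $\{(y,x,x'):f(y,x)=f(y,x')\}$ is $g$-invariant. Since $g$ is mixing on $[0,1]^G$, this set depends only on $y$. Its fibers over $Y$ have positive measure because $K$ is countable, so it is conull.
\end{proof}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item A join of countably many strongly simple relations that contain a common ergodic relation is strongly simple.
\item If $\cR$ is ergodic and $\mu(E)>0$, then $\cR$ is strongly simple if and only if $\cR_E$ is.
\item If $\cU$ is strongly simple, then every cocycle from $\Delta\times\cU$ into a countable group is a coboundary.
\item Every finite-index subrelation of a strongly simple relation is given by a finite partition.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $c=df_i$ on the $i$-th relation. The function $f_1^{-1}f_i$ is invariant under the common ergodic relation, so it is constant. Hence $c=df_1$ on every one of the relations.

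(2) Let $r:X\to E$ be a Borel retraction with graph in $\cR$. Any cocycle $c$ of $\cR$ is cohomologous to $(x,y)\mapsto c(rx,ry)$. The same formula extends any cocycle of $\cR_E$ to $\cR$.

(3) Let $\Delta$ be equality on $Y$ and let $c_y$ be the cocycle on the fiber over $y$. The set of pairs $(y,f)\in Y\times L^0(X,K)$ with $c_y=df$ is Borel. Its sections are nonempty, and they are countable by ergodicity. Apply the Lusin--Novikov theorem.

(4) Let $\cT\le\cS$ have index $n$. Choose, in a Borel way, bijections $e_x$ from $\{1,\dots,n\}$ to the set of $\cT$-classes in $[x]_\cS$. The cocycle $e_x^{-1}e_y\in\Sym(n)$ equals some $df$, so $e_xf(x)$ depends only on $[x]_\cS$. Then $\cT$ is given by the map $p(x)=(e_xf(x))^{-1}([x]_\cT)$.
\end{proof}

\begin{prop}\label{prop:seed}
Every ergodic hyperfinite relation $\cH$ on a nonatomic space is contained in a strongly simple relation of cost one.
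\end{prop}

\begin{proof}
For $p=2,3$ let $G_p=SL_3(\F_p[t])$, which has property (T), and let $\cR_p$ be the orbit relation of $[0,1]^{G_p}$. The root subgroups $E_{12},E_{13},E_{23},E_{21},E_{31},E_{32}$ generate $G_p$, and consecutive ones commute. So $\Cost(\cR_p)=1$ by (C1) and (C2). The subgroup $A_p=E_{12}$ is infinite abelian of exponent $p$ and normally generates $G_p$. By Dye's theorem we can realize $\cR_2$ and $\cR_3$ on one space so that $A_2$ and $A_3$ both have orbit relation $\cH$. The relation $\cR_2\vee\cR_3$ has cost one by (C2).

Let $c$ be a cocycle of $\cR_2\vee\cR_3$. By Theorem \ref{thm:popa} we may assume that $c(g,x)=\rho_2(g)$ for $g\in G_2$ and $c(g,x)=f(gx)\rho_3(g)f(x)^{-1}$ for $g\in G_3$, where $\rho_2,\rho_3$ are homomorphisms. Let $E$ be a set of positive measure on which $f$ is constant. The values of $c$ on $\cH_E$ have order dividing both $2$ and $3$, so they are trivial. By mixing, $\mu(gE\cap E)>0$ for all but finitely many $g\in A_p$. Hence $\rho_p$ is trivial on $A_p$, and therefore on $G_p$. Now $f$ is $\cH$-invariant, so it is constant and $c$ is trivial.
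\end{proof}

\section{An embedding theorem}\label{sec:embed}

\begin{thm}\label{thm:embed}
Every relation on a nonatomic space is contained in a strongly simple relation of cost one.
\end{thm}

We first treat relations with a hyperfinite direct factor.

\begin{lem}\label{lem:product}
Let $\cW$ and $\cH$ be relations on nonatomic spaces $X_1$ and $X_2$, with $\cH$ ergodic and hyperfinite. Then $\cW\times\cH$ is contained in a strongly simple relation of cost one.
\end{lem}

\begin{proof}
After enlarging $\cW$ we may assume it is ergodic. Let $\phi_1,\phi_2,\ldots\in[\cW]$ generate $\cW$. Identify $X_2$ with a Bernoulli space $\N^\Z$ of full support so that $\cH$ is generated by the left shift $s$. Define $\kappa\in[\cW\times\cH]$ by
$$\kappa(x,\omega)=(\phi_{\omega_0}x,s\omega).$$

\noindent{\bf Claim}. If $K$ is countable and $f:X_1\times X_2\to K$ satisfies $f(\kappa(x,\omega))=h(x,\omega_0)f(x,\omega)$ for some $h$, then $f$ depends only on $x$.

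\begin{proof}[Proof of Claim]
Let $z$ be a random point and let $z'$ be obtained from it by resampling the $\omega_i$ with $i<0$. For $n\ge0$, $f(z)=f(z')$ if and only if $f(\kappa^nz)=f(\kappa^nz')$. The points $\kappa^nz$ and $\kappa^nz'$ both have the product law. They agree in $X_1$ and in all coordinates $i\ge-n$ of $X_2$. Approximating $f$ by a function of $x$ and finitely many $\omega_i$ shows that $f(\kappa^nz)=f(\kappa^nz')$ with probability tending to $1$. So $f$ is a function of $(x,(\omega_i)_{i\ge0})$. The same argument with $\kappa^{-1}$ shows that it is a function of $(x,(\omega_i)_{i<0})$. By independence it is a function of $x$.
\end{proof}

In particular $\kappa$ is ergodic. Proposition \ref{prop:seed} gives strongly simple relations of cost one $\cU\supset\cH$ on $X_2$ and $\cU'$ on $X_1\times X_2$ with $\kappa\in[\cU']$. The relation $\cW\times\cU$ has cost one by (C4), applied to $\Delta\times\cU$. So $\cV=(\cW\times\cU)\vee\cU'$ has cost one by (C2).

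Let $c$ be a cocycle of $\cV$. By Lemma \ref{lem:basic}(3) we may assume it is trivial on $\Delta\times\cU$. Then $c(\phi_i\times\id,(x,\omega))$ is $\cU$-invariant in $\omega$, so it is a function $h(x,i)$. Write $c=df$ on $\cU'$. The Claim applies to $f$, so $f=f(x)$ and $h(x,i)=f(\phi_ix)f(x)^{-1}$. Thus $c=df$ on $\cW\times\cU$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Take $X=\prod_{n\ge2}\Z/n\Z$ with Haar measure, and let $\cH$ be the relation of agreeing in all but finitely many coordinates. Let $\Omega$ be the union of the full groups of all strongly simple relations of cost one that contain $\cH$. By Lemma \ref{lem:basic}(1) and (C2), every countable subset of $\Omega$ lies in a single such full group. So $\Omega$ is a group, and it contains $[\cH]$. Since every relation is generated by countably many automorphisms \cite{FM77}, it suffices to show that each $\phi\in\Aut(X,\mu)$ lies in $\Omega$.

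\medskip
\noindent{\bf Step 1}. {\em We may assume that $\phi$ is a homeomorphism.}

Let $\cA$ be the algebra of clopen sets and $\cB=\phi\cA$. Each of these algebras is countable and dense in the measure algebra. Its members have rational measure, and each member contains members of every smaller rational measure.

We construct $h_n\in[\cH]$ and increasing finite partitions $\cD_n\subset\cA\cap h_n\cB$, starting with the identity and the trivial partition. At stage $n$ we are given a set $D$ in one of the algebras $\cA$, $h_n\cB$. Let $\cD'$ be the refinement of $\cD_n$ by $D$. The other algebra contains a refinement $\cD''$ of $\cD_n$ whose atoms have the same measures as those of $\cD'$ and approximate them as closely as we wish. By ergodicity there is $g\in[\cH]$, with support of measure less than $2^{-n}$, which preserves each atom of $\cD_n$ and carries the one of $\cD',\cD''$ taken from $h_n\cB$ to the one taken from $\cA$. Let $\cD_{n+1}$ be the latter partition and let $h_{n+1}=gh_n$.

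The $h_n$ converge in the uniform metric to some $h\in[\cH]$, and $h^{-1}D=h_n^{-1}D$ for $D\in\cD_n$. Arrange that each $A\in\cA$ is treated at some stage, and that for each $B\in\cB$ the set $h_nB$ is treated at some stage $n$. Then $h\cB=\cA$, so $h\phi$ agrees a.e.\ with a homeomorphism.

\medskip
Let $\cP_n$ be the partition according to the first $n$ coordinates.

\medskip
\noindent{\bf Step 2}. {\em We may assume that $\phi$ is a homeomorphism preserving $\cP_n$ for infinitely many $n$.}

Choose $n_1<n_2<\cdots$ so that each term of the sequence
$$\cP_{n_1},\ \phi^{-1}\cP_{n_2},\ \cP_{n_3},\ \phi^{-1}\cP_{n_4},\ \ldots$$
refines the previous one. The $k$-th term has $|\cP_{n_k}|$ atoms of equal measure. So there is a measure-preserving homeomorphism $\psi$ that carries the $k$-th term to $\cP_{n_k}$ for every $k$. Then $\psi$ preserves $\cP_{n_k}$ for odd $k$, and $\psi\phi^{-1}$ preserves $\cP_{n_k}$ for even $k$. If both lie in $\Omega$, so does $\phi$.

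\medskip
\noindent{\bf Step 3}. {\em Such a $\phi$ lies in $\Omega$.}

Group the coordinates into consecutive blocks, $X=\prod_{k\ge1}X_k$, with each block ending at an $n$ for which $\phi$ preserves $\cP_n$. Take the blocks so long that $|X_{k+1}|$ is a multiple of $2\cdot(|X_1\times\cdots\times X_k|!)$. Then $\phi$ is {\bf triangular}:
$$(\phi x)_k=\phi_k(x_1,\dots,x_{k-1})\,x_k,\qquad \phi_k(x_1,\dots,x_{k-1})\in\Sym(X_k).$$
Let $\phi'$ be given by this formula for even $k$ and by $(\phi'x)_k=x_k$ for odd $k$. The map $\phi\phi'^{-1}$ is triangular and fixes the even blocks. So we may assume that $\phi$ fixes all odd blocks or all even blocks. We treat the first case; the second is the same.

Let $E=\prod_kX_{2k}$. Let $G_k$ be the group of triangular permutations of $X_2\times X_4\times\cdots\times X_{2k}$, with $G_0$ trivial. The compact group $G=\varprojlim G_k$ acts on $E$. By the choice of blocks we can write $X_{2k+1}=L_k\times M_k$ with $|L_k|=|G_k|/|G_{k-1}|$ and $|M_k|\ge2$. Choose bijections $L_1\times\cdots\times L_k\to G_k$ compatible with the projections. They identify $\prod_kL_k$ with $G$ and the product measure with Haar measure. With $M=X_1\times\prod_kM_k$ we now have
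$$X=E\times G\times M,\qquad \phi(e,g,m)=(\phi_{g,m}e,\,g,\,m),\qquad \phi_{g,m}\in G.$$
By triangularity, the image of $\phi_{g,m}$ in $G_k$ depends only on $m$ and the image of $g$ in $G_{k-1}$. By induction on $k$, for fixed $m$ the map $g\mapsto\phi_{g,m}g$ induces a permutation of each $G_k$. Hence
$$\alpha(e,g,m)=(e,\,\phi_{g,m}g,\,m),\qquad \tau(e,g,m)=(ge,\,g,\,m)$$
are measure-preserving bijections, and direct substitution gives $\phi=\alpha^{-1}\tau\alpha\tau^{-1}$.

The relation $\cH$ is the product of the corresponding relations on $E$, $G$ and $M$. The map $\alpha$ is the product of $\id_E$ with an automorphism of $G\times M$. The map $\tau$ is the product of $\id_M$ with an automorphism of $E\times G$. So $\alpha,\tau\in\Omega$ by Lemma \ref{lem:product}.
\end{proof}

The use of the coordinate $g$ in Step 3 imitates the borrowed registers of reversible computation.

\section{Amalgams over hyperfinite relations}\label{sec:amalgam}

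\begin{defn}
Relations $\cT_i\supset\cH$ are {\bf free over $\cH$} if, off a null set, there is no closed path $x_0,\dots,x_m=x_0$ with $m\ge1$, $(x_{j-1},x_j)\in\cT_{i_j}\setminus\cH$ and $i_j\ne i_{j+1}$.
\end{defn}

The join is then the amalgamated free product of \cite{Ga00}. Freeness passes to intermediate relations $\cH\le\cT_i'\le\cT_i$ and is compatible with grouping the factors. Cocycles on the $\cT_i$ that agree on $\cH$ extend to the join. The next lemma is a version, over $\cH$, of T\"ornquist's theorem that two actions can be put in free position \cite{To06}.

\begin{lem}\label{lem:free}
Let $\cH$ be an ergodic hyperfinite relation on a nonatomic space and let $\cT,\cU\supset\cH$. There is $\theta\in\Aut(\cH)$ such that $\cT$ and $\theta\cU\theta^{-1}$ are free over $\cH$.
\end{lem}

\begin{proof}
Take $X=\{0,1\}^\N$, with $\cH$ the relation of eventual equality. Let $g_1,g_2,\ldots\in\Aut(X,\mu)$ have graphs covering $\cT\cup\cU$. Divide $\N$ into consecutive intervals $I_k$ with $|I_k|\ge k$, so long that for $j\le k$
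$$\mu\{x:\ (x,g_jx)\notin\cH \text{ and } x|_{I_k}=(g_jx)|_{I_k}\}<2^{-k}.$$
Call $x$ and $y$ {\bf apart} if $x|_{I_k}\ne y|_{I_k}$ for all large $k$. The Borel--Cantelli lemma gives two facts. For each $y$, almost every $x$ is apart from $y$. For almost every $x$ and every $j$, either $(x,g_jx)\in\cH$ or $x$ and $g_jx$ are apart.

Let $\theta=(\theta_k)$ be a Haar random element of $\prod_k\Sym(\{0,1\}^{I_k})\le\Aut(\cH)$. Fix $z_0\in X$, signs $\epsilon_i$ and indices $j_i$, and put
$$z_{2i+1}=\theta^{\epsilon_i}z_{2i},\qquad z_{2i+2}=g_{j_i}z_{2i+1}.$$
We claim that almost surely, if $(z_{2i+1},z_{2i+2})\notin\cH$ for all $i<m$, then $z_0,\dots,z_{2m}$ are pairwise apart.

Assume this for $m$ and condition on $z_0,\dots,z_{2m}$. The $\theta_k$ are then independent, and each is uniform subject to at most $m$ prescribed values. These prescriptions involve only $z_0,\dots,z_{2m-1}$, which are apart from $z_{2m}$. So the blocks $z_{2m+1}|_{I_k}$ are independent. Each is uniform on a nonempty set, and for large $k$ that set omits at most $m$ points of $\{0,1\}^{I_k}$. Since $\sum_k2^{-|I_k|}<\infty$, the conditional law of $z_{2m+1}$ is absolutely continuous with respect to $\mu$. So is that of $z_{2m+2}$. The two facts above now give the claim for $m+1$.

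By Fubini's theorem, for almost every $\theta$ the claim holds for almost every $z_0$ and all choices of signs and indices. Suppose some closed path violates freeness. A shortest one has even length $2l$, and we may start it with a step in $\theta\cU\theta^{-1}$. It gives a sequence as above, with signs $-,+,-,+,\dots$, such that $z_{4l}=z_0$. This contradicts the claim.
\end{proof}

A relation is {\bf finitely generated} if finitely many elements of its full group generate it. Ergodic relations of finite cost are finitely generated \cite[\S27]{KM04}.

\begin{prop}\label{prop:additive}
Let $\cT_1,\cT_2,\ldots$ be finitely or countably many finitely generated relations that are free over an aperiodic hyperfinite relation $\cH$. Let $\cS$ be their join. Then $\beta_1(\cS)=\sum_i\beta_1(\cT_i)$. If there are finitely many of them, then $\Cost(\cS)-1=\sum_i(\Cost(\cT_i)-1)$.
\end{prop}

\begin{proof}
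The statement on cost is \cite[Th\'eor\`eme IV.15]{Ga00}. The other is a Mayer--Vietoris computation, which we include.

A finite list $\Phi$ in $[\cS]$ draws a graph with labelled edges on each $\cS$-class. Let $Z(\Phi)$ be the Hilbert $L(\cS)$-module of $\ell^2$ one-cycles of these graphs, and let $B(\Phi)$ be the closed span of the finite cycles. If $\Phi$ generates an aperiodic relation, then $\dim Z(\Phi)=|\Phi|-1$, and that relation has $\beta_1=\dim Z(\Phi)-\dim B(\Phi)$. If increasing lists $\Psi_n$ generate $\cS$, then
\begin{equation}\label{eq:limit}
\beta_1(\cS)=\lim_n\lim_m\big(\dim Z(\Psi_n)-\dim(Z(\Psi_n)\cap B(\Psi_m))\big).
\end{equation}
These formulas are the definition of $\beta_1$ in \cite[\S3]{Ga02}, applied to the complex obtained by filling all finite cycles.

Let $\phi$ generate $\cH$. Let $\Phi_i$ generate $\cT_i$, with the label $\phi$ common to all the lists and the other labels distinct. Put $\Psi_m=\Phi_1\cup\dots\cup\Phi_m$. Divide a closed path in $\Psi_m$ into segments, each using a single $\Phi_i$. By freeness some segment has $\cH$-related endpoints. Replacing it by a $\phi$-path reduces the number of segments. By induction, $B(\Psi_m)$ is the closed span of $B(\Phi_1),\dots,B(\Phi_m)$.

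Let $p$ be the projection that deletes the $\phi$-edges. It is injective on cycles, because a line carries no nonzero $\ell^2$ cycle. The modules $pB(\Phi_i)$ live on disjoint sets of edges. Hence for $m\ge n$,
$$\dim\big(Z(\Psi_n)\cap B(\Psi_m)\big)=\sum_{i\le n}\dim B(\Phi_i).$$
Also $\dim Z(\Psi_n)=\sum_{i\le n}\dim Z(\Phi_i)$. Substitute these in \eqref{eq:limit}.
\end{proof}

\begin{cor}\label{cor:sum}
Let $\cT_1,\cT_2,\ldots$ be finitely or countably many ergodic relations of finite cost on nonatomic spaces, with ergodic hyperfinite subrelations $\cH_i\le\cT_i$. The $\cT_i$ can be transported to the space of $\cT_1$ so that all $\cH_i$ equal $\cH_1$, the $\cT_i$ are free over $\cH_1$, and their join $\cS$ satisfies
$$\beta_1(\cS)=\sum_i\beta_1(\cT_i),\qquad \Cost(\cS)-1=\sum_i(\Cost(\cT_i)-1).$$
\end{cor}

\begin{proof}
By Theorem \ref{thm:embed} choose $\cV_i\supset\cT_i$ of cost one. By Dye's theorem and Lemma \ref{lem:free}, place $\cV_2,\cV_3,\ldots$ in turn so that $\cH_i=\cH_1$ and $\cV_i$ is free from $\bigvee_{j<i}\cV_j$ over $\cH_1$. By Proposition \ref{prop:additive} and (C2), it remains only to bound $\Cost(\cS)$ from below when the list is infinite.

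The relation $\cW=\bigvee_{i>n}\cV_i$ has cost one. The relations $\cT_1,\dots,\cT_n,\cW$ are free over $\cH_1$, and their join is $\cS\vee\cW$. So for every $n$,
$$\sum_{i\le n}(\Cost(\cT_i)-1)=\Cost(\cS\vee\cW)-1\le\Cost(\cS)-1.\qedhere$$
\end{proof}

\section{Cocycle superrigidity with positive first $\ell^2$-Betti number}\label{sec:rigid}

Fix a finite set $L$ of letters and a letter $a\in L$. Fix a sequence $\ell_1,\dots,\ell_n$ in $L$ in which every letter occurs at least three times. Let $A$ be the free group on $L\sqcup\{b_1,\dots,b_{n-1}\}$, and put
$$w=\ell_nb_{n-1}\ell_{n-1}\cdots b_1\ell_1,\qquad J=\langle b_1,\dots,b_{n-1},w\rangle,\qquad \Gamma=A*_J(J\times\langle t\rangle).$$
So $\Gamma$ is obtained from $A$ by adding a generator $t$ that commutes with the $b_j$ and with $w$. It is finitely presented and torsion-free. The {\bf height} is the homomorphism $\chi:\Gamma\to\Z$ that sends $a$ to $1$ and the other generators to $0$.

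Let $\sigma$ be an ergodic measure-preserving automorphism of a probability space $Y$, which may be a single point. Let $B=[0,1]^\Gamma$, and let $\cR_Y$ be the orbit relation of the free action
$$g(y,x)=(\sigma^{\chi(g)}y,gx)\qquad\text{on } Y\times B.$$

The case $L=\{a\}$, $n=100$ is the group of \cite{OA26}, up to renumbering the $b_j$. The main theorem of that preprint includes the following.

\begin{thm}[\cite{OA26}]\label{thm:OA}
If $L=\{a\}$ and $n=100$, then the orbit relation of $\Gamma\cc[0,1]^\Gamma$ has cost $>1$.
\end{thm}

The upper bound in the next lemma is the height argument of \cite{OA26}.

\begin{lem}\label{lem:cost}
We have $\beta_1(\Gamma)=|L|-1$. If $Y$ is nonatomic, then $\Cost(\cR_Y)=|L|$.
\end{lem}

\begin{proof}
The group $\Gamma$ has a presentation with $|L|+n$ generators and $n$ relators. The Euler characteristic of the presentation complex gives $\beta_1(\Gamma)\ge|L|-1$. By Gaboriau's inequality it now suffices to show that $\Cost(\cR_Y)\le|L|$ for nonatomic $Y$.

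The orbit relation of $J\times\langle t\rangle$ has cost one by (C4). Let $a$ occur $d$ times in $w$, and let $E\subset Y$ have small positive measure. Adjoin the letters of $L\setminus\{a\}$ everywhere, and adjoin $a$ over $E\cup\sigma E\cup\dots\cup\sigma^{d-2}E$. The total cost is at most $|L|+(d-1)\mu(E)$.

The $a$-steps of a path spelling $w$ begin over points $y,\sigma y,\dots,\sigma^{d-1}y$, and the endpoints of the path are related by $J$. So if the generated relation contains all $a$-steps over $y,\dots,\sigma^{d-2}y$, it contains all those over $\sigma^{d-1}y$. By induction it contains the $a$-steps over $\bigcup_{k\ge0}\sigma^kE=Y$.
\end{proof}

\begin{thm}\label{thm:rigid}
Every cocycle of $\Gamma\cc Y\times B$ into a countable group is cohomologous to one that depends only on $(g,y)\in\Gamma\times Y$.
\end{thm}

Following Popa, we compare a cocycle with a small deformation of itself. Since the target is discrete, the two disagree on a sparse random set. An entropy inequality will show that this set is empty. The inequality is a form of \cite[Theorem 1]{BGH19}, which goes back to Bowen's $f$-invariant. We give a short proof in the spirit of \cite{CHV20}. For related constraints on sparse factors of i.i.d., see \cite{CMP25,Fr25}.

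\begin{lem}\label{lem:entropy}
Let a countable group $N$ act freely on a countable set $I$. Let it also act freely, with finitely many orbits, on a locally finite bipartite forest without isolated vertices, preserving the parts $V$ and $W$. Let $\omega=(\omega_i)_{i\in I}$ be i.i.d. For $v\in V$ let $\xi_v$ be a $\{0,1\}$-valued function of $\omega$, with $\xi_{\gamma v}(\gamma\omega)=\xi_v(\omega)$ for $\gamma\in N$. For $g\in W$ put $\xi_g=(\xi_v)_{v\sim g}$. Then the Shannon entropies satisfy
$$\sum_{v\in V/N}(\deg v-1)H(\xi_v)\le\sum_{g\in W/N}H(\xi_g).$$
\end{lem}

\begin{proof}
By approximation we may assume that each $\xi_v$ depends on finitely many coordinates. Order $I$ by independent uniform labels. For $u\in V\cup W$, let $\varphi(u,i)$ be the mutual information of $\xi_u$ and $\omega_i$ given the earlier coordinates, averaged over the order. The chain rule gives $\sum_i\varphi(u,i)=H(\xi_u)$. If $v\sim g$, then $\xi_v$ is a function of $\xi_g$, so $\varphi(v,i)\le\varphi(g,i)$.

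Choose a root in each tree. Every $v\in V$ has at least $\deg v-1$ children, and every $g\in W$ has at most one parent. So for each $i$,
$$\sum_{v\in V}(\deg v-1)\varphi(v,i)\le\sum_{g\in W}\varphi(g,i).$$
Sum over $i\in I/N$. Since $\varphi$ is invariant under the diagonal action, a sum over $V\times(I/N)$ equals the sum over $(V/N)\times I$, and likewise for $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Theorem \ref{thm:popa} we may assume that $c(g,(y,x))$ does not depend on $x$ when $g\in J\times\langle t\rangle$. We show that the same then holds for $g\in L$.

Put $u_1=e$ and $u_{j+1}=b_j\ell_ju_j$. For $z=(y,x)$, the cocycle identity writes $c(w,z)$ as the product of the $n$ terms $c(\ell_j,u_jz)$, separated by values of $c$ on the $b_j$. Therefore
\begin{equation}\label{eq:check}
\text{$y$ and any $n-1$ of the terms $c(\ell_j,u_jz)$ determine the remaining term.}
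\end{equation}
Form a bipartite graph whose {\bf variables} are the elements of $L\times\Gamma$ and whose {\bf checks} are the elements of $\Gamma$. The check $g$ is joined to the variables $(\ell_j,u_jg)$ for $1\le j\le n$. Every variable has degree between $3$ and $n$. The variable $(\ell,g)$ and the check $g$ are said to have height $\chi(g)$. Adjacent vertices differ in height by at most $n$.

\medskip
\noindent{\bf Claim 1}. The graph is a forest.

\begin{proof}[Proof of Claim 1]
A cycle would give an identity $u_{j_k}^{-1}u_{i_k}\cdots u_{j_1}^{-1}u_{i_1}=e$ in which consecutive indices are distinct. The set $L\cup\{u_2,\dots,u_n\}$ is a free basis of $A$. Deleting an occurrence of $u_1=e$ brings together two letters with the same exponent. So after these deletions the word is reduced and nonempty, a contradiction.
\end{proof}

Fix $k\in\N$. Let $x,x',\tau$ be independent uniform points of $B$, and put $\omega=(x,x',\tau)$. For $r\in[0,1]$ define
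$$x^r(g)=\begin{cases}x'(g)&\text{if }|\chi(g)|\le k\text{ and }\tau(g)<r,\\ x(g)&\text{otherwise.}\end{cases}$$
Each $x^r$ is uniform in $B$. For fixed $y\in Y$ and a variable $v=(\ell,g)$, let $\xi_v$ be the indicator of the event
$$c(\ell,g(y,x))\ne c(\ell,g(y,x^r)),$$
and let $p_v(r)$ be its probability. Approximation by functions of finitely many coordinates shows that $p_v(r)$ is continuous in $r$. Clearly $p_v(0)=0$.

The group $N=\Ker\chi$ fixes $y$ and commutes with the map $\omega\mapsto x^r$. It acts freely on the forest by right translation, and the $\xi_v$ are equivariant. So $p_v(r)$ depends only on $y$, $r$, the letter $\ell$ and the height of $v$. By \eqref{eq:check}, almost surely no check has exactly one neighbor with $\xi_v=1$.

Given heights $h_-<h_+$, consider the subforest formed by the checks with height in $[h_-,h_+]$ and all their neighbors. It has finitely many $N$-orbits. Let $V_\partial$ represent the orbits of its variables with height within $n$ of $h_-$ or $h_+$. Let $V_\circ$ represent its other orbits of variables. Put $\eta(p)=p\log(1/p)$ and $\delta=e^{-3(n+2)}$.

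\medskip
\noindent{\bf Claim 2}. If $p_v(r)\le\delta$ for all $v\in V_\circ$, then
$$\sum_{v\in V_\circ}p_v(r)\le\sum_{v\in V_\partial}\big(\eta(p_v(r))+n(n+1)p_v(r)\big).$$

\begin{proof}[Proof of Claim 2]
For a check $g$ let $q$ be the probability that $\xi_g\ne0$. Then $q\ge p_v$ for each $v\sim g$. Since there is never exactly one neighbor with $\xi_v=1$, also $q\le\frac12\sum_{v\sim g}p_v$. Hence
$$H(\xi_g)\le\eta(q)+(n+1)q\le\frac12\sum_{v\sim g}\big(\eta(p_v)+(n+1)p_v\big).$$
Moreover $H(\xi_v)\ge\eta(p_v)$. Let $d_v$ be the degree of $v$ in the subforest. Lemma \ref{lem:entropy} gives
$$\sum_{v\in V_\circ\cup V_\partial}\big((d_v-2)\eta(p_v)-(n+1)d_vp_v\big)\le0.$$
For $v\in V_\circ$ we have $d_v\ge3$. So $(d_v-2)\eta(p_v)\ge d_v(n+2)p_v$, and the term is at least $p_v$. For $v\in V_\partial$ the term is at least $-\eta(p_v)-n(n+1)p_v$.
\end{proof}

\noindent{\bf Claim 3}. For a.e.\ $y$ there are arbitrarily large $h_+$ and arbitrarily negative $h_-$ for which $\sum_{v\in V_\partial}\sup_rp_v(r)$ is arbitrarily small.

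\begin{proof}[Proof of Claim 3]
Let $f$ be a function of $y$ and finitely many coordinates of $x$ that agrees with $c(\ell,\cdot)$ outside a set of measure $\epsilon$. If $|\chi(g)|$ is large, then $f(g(y,x))=f(g(y,x^r))$ for all $r$. Therefore
$$\int_Y\sup_rp_{(\ell,g)}(r)\,dy\le2\epsilon.$$
So the sum of $\sup_rp_v(r)$ over the orbits of variables with height within $n$ of $h$ tends to $0$ in $L^1(Y)$ as $h\to\pm\infty$. Apply Fatou's lemma in each direction.
\end{proof}

Fix a typical $y$ and $0<\epsilon<\delta$. By Claim 3 we can choose $h_-<-n$ and $h_+>n$ so that the right side in Claim 2 is at most $\epsilon$ for every $r$. The continuous function $F(r)=\sum_{v\in V_\circ}p_v(r)$ vanishes at $0$, and by Claim 2 it takes no value in $(\epsilon,\delta]$. So $F(1)\le\epsilon$. Since $\epsilon$ is arbitrary, $p_{(\ell,e)}(1)=0$ for each $\ell\in L$.

Thus $c(\ell,(y,x))$ is unchanged when all coordinates of $x$ with $|\chi|\le k$ are resampled. This holds for every $k$, so by Kolmogorov's zero-one law $c(\ell,(y,x))$ does not depend on $x$.
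\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Take $|L|=2$ and $n=6$. The first statement follows from Lemma \ref{lem:cost} and from Theorem \ref{thm:rigid} with $Y$ a point.

For the second, use the classical construction of Higman, Neumann and Neumann. It gives torsion-free groups $\Gamma_0=\Gamma$ and $\Gamma_{i+1}=\langle\Gamma_i,s_i\mid s_ig_is_i^{-1}=g_i'\rangle$, with $g_i,g_i'\ne e$, such that all nontrivial elements of $G=\bigcup_i\Gamma_i$ are conjugate. In particular $G$ is simple.

Let $\mathsf U$ be the algebra of operators affiliated with $L(G)$. For any subgroup of $G$, the number $\beta_1$ is the dimension of $H_1(\,\cdot\,;\mathsf U)$ \cite{Lu02}. Infinite cyclic subgroups have zero homology with these coefficients, since $1-g$ is invertible in $\mathsf U$. So the Mayer--Vietoris sequence gives $H_1(\Gamma_i;\mathsf U)\cong H_1(\Gamma_{i+1};\mathsf U)$. Passing to the direct limit, $\beta_1(G)=1$.

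Let $c$ be a cocycle of $G\cc[0,1]^G$. We may assume that it is a homomorphism on $\Gamma_0$. If it is a homomorphism $\rho$ on $\Gamma_i$, then $c(s_i,g_ix)\rho(g_i)=\rho(g_i')c(s_i,x)$. By Lemma \ref{lem:descent}, $c(s_i,\cdot)$ is constant. So $c$ is a homomorphism on $G$. The last sentence of the theorem now follows from \cite[Theorem 5.1 and Proposition 5.3]{Bo17}.
\end{proof}

Simple groups with $\beta_1>0$ were constructed earlier by Osin and Thom \cite{OT13}. Next we remove the cocycles that Theorem \ref{thm:rigid} leaves.

\begin{prop}\label{prop:kill}
There is a strongly simple relation with the same cost and the same $\beta_1$ as $\cR_Y$.
\end{prop}

\begin{proof}
Let $s_1,\dots,s_m$ be the generators of $\Gamma$ other than $a$. Let $\cT_0$ and $\cH_i$ be the orbit relations of $\Gamma$ and of $s_i$ on $B$. Each $\cH_i$ is ergodic. By Proposition \ref{prop:seed} and Lemma \ref{lem:free}, choose in turn strongly simple relations $\cU_i\supset\cH_i$ of cost one, with $\cU_i$ free from $\cT_{i-1}$ over $\cH_i$. Put $\cT_i=\cT_{i-1}\vee\cU_i$.

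The height is a $\Z$-valued cocycle on $\cT_0$ that vanishes on each $\cH_i$. So it extends to a cocycle $\chi$ on $\cT_m$ that vanishes on each $\cU_i$. Let $\widetilde\cT_i$ be the relation on $Y\times B$ that joins $(y,x)$ to $(\sigma^{\chi(x',x)}y,x')$ whenever $(x',x)\in\cT_i$. Then $\widetilde\cT_0=\cR_Y$. Also $\widetilde\cT_i$ is the join of $\widetilde\cT_{i-1}$ and $\Delta\times\cU_i$, and these two are free over $\Delta\times\cH_i$.

The element $a$ acts ergodically on $Y\times B$. Let $\cU$ be a strongly simple relation of cost one that contains the orbit relation of $a$ and is free from $\widetilde\cT_m$ over it. Put $\cT=\widetilde\cT_m\vee\cU$. By Proposition \ref{prop:additive}, $\cT$ has the same cost and $\beta_1$ as $\cR_Y$.

Let $c$ be a cocycle of $\cT$. By Theorem \ref{thm:rigid} we may assume that on $\cR_Y$ it depends only on $(g,y)$. By Lemma \ref{lem:basic}(3), $c=df_i$ on $\Delta\times\cU_i$. Lemma \ref{lem:descent}, applied to $s_i$, shows that $f_i$ depends only on $y$. So $c$ is trivial on $\Delta\times\cU_i$. In the same way $c=df$ on $\cU$, where $f$ depends only on $y$. Thus $c=df$ on $\cU$ and on every $\Delta\times\cU_i$, and these relations generate $\cT$.
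\end{proof}

\section{Normal subrelations without ergodicity}\label{sec:normal}

Let $P$ be the projective plane over the $2$-adic field $\Q_2$, with its $SL_3(\Z_2)$-invariant probability measure $\mu$. The group $\Lambda=SL_3(\Z)$ has property (T) and is dense in $SL_3(\Z_2)$. We apply property (T) to measures near the diagonal of $P\times P$. This idea comes from Ioana's work on profinite actions \cite{Io11}.

\begin{prop}\label{prop:normal}
Let $\cS$ be a strongly simple relation on $(P,\mu)$ that contains the orbit relation of $\Lambda$. Then every normal subrelation of $\cS$ is finite or is given by a partition.
\end{prop}

\begin{proof}
Let $\cN$ be the kernel of a morphism $c:\cS\to\cG$ to a discrete Borel groupoid. Put $\pi(x)=c(x,x)\in\cG^0$, and let $\cE$ be the countable Borel equivalence relation that $\cG$ induces on $\cG^0$. The map $\pi$ is $\cN$-invariant and sends $\cS$-classes into $\cE$-classes.

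Suppose first that $\pi_*\mu$ has an atom $o$. By ergodicity, $\pi$ takes its values in the $\cE$-class of $o$. Choose an arrow $\gamma_z$ from $o$ to each point $z$ of this class. The cocycle $\gamma_{\pi(x)}^{-1}c(x,y)\gamma_{\pi(y)}$ takes values in the isotropy group of $o$, so it equals some $df$. Then $\cN$ is given by the map $x\mapsto(\pi(x),f(x))$, which has countable range.

Now suppose that $\pi_*\mu$ has no atoms. Let $P_\infty$ be the union of the infinite $\cN$-classes. We assume $\mu(P_\infty)>0$ and derive a contradiction.

For a $\sigma$-algebra $\cB$, let $\nu_\cB$ be the relatively independent self-joining of $\mu$ over $\cB$. Let $\cA$ be the $\sigma$-algebra generated by $\pi$. Let $\cP_n$ be the $\Lambda$-invariant partition of $P$ given by reduction modulo $2^n$. Put $\nu_n=\nu_{\cA\vee\cP_n}$.

\medskip
\noindent{\bf Claim}. For each $g\in\Lambda$, $\|g_*\nu_n-\nu_n\|\to0$ in total variation.

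\begin{proof}[Proof of Claim]
Let $\cQ$ be a countable partition of $P$ and let $\cB\supset\cP_n$. On the set $\bigcup_{E\in\cQ}E\times E$ we have $\nu_{\cB\vee\cQ}\ge\nu_\cB$. The $\nu_\cB$-measure of this set is
$$\sum_{E\in\cQ}\|\mathbb E(1_E|\cB)\|_2^2\ \ge\ \sum_{E\in\cQ}\|\mathbb E(1_E|\cP_n)\|_2^2,$$
and the right side tends to $1$. So $\|\nu_{\cB\vee\cQ}-\nu_\cB\|\to0$ as $n\to\infty$, uniformly in $\cB\supset\cP_n$.

By \cite{FM77} there is a countable partition $\cQ$ such that, on each of its atoms, $\pi\circ g^{-1}$ is $\pi$ followed by a Borel automorphism of $\cG^0$. Then $g\cA\vee\cQ=\cA\vee\cQ$. Apply the previous paragraph to $\cB=\cA\vee\cP_n$ and to $\cB=g\cA\vee\cP_n$.
\end{proof}

The conditional measures of $\mu$ over $\cA$ are $\cN$-invariant, so they have no atoms in $P_\infty$. The same is then true over $\cA\vee\cP_n$. Hence the restriction $\nu_n'$ of $\nu_n$ to the complement of the diagonal has mass at least $\mu(P_\infty)$. The measures $\nu_n'$ are almost invariant, and they are carried by the invariant set
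$$D=\{(x,x'):\ x\ne x',\ (\pi(x),\pi(x'))\in\cE\}.$$
Let $\lambda$ be a sum of all $\Lambda$-translates of all the $\nu_n'$, with positive summable weights. The functions $\sqrt{d\nu_n'/d\lambda}$ are almost invariant vectors in the Koopman representation on $L^2(\lambda)$, with norms bounded below. By property (T) there is a nonzero invariant vector. This gives a nonzero finite $\Lambda$-invariant measure $\nu$ carried by $D$. By density, $\nu$ is $SL_3(\Z_2)$-invariant.

Any two distinct points of $P$ can be moved by $SL_3(\Z_2)$ to $[1:0:0]$ and $[1:2^m:0]$, where $m\ge0$ is the largest integer such that they agree modulo $2^m$. So off the diagonal there are countably many orbits, and each is open. On each of them $\nu$ is a multiple of $\mu\times\mu$. But $(\mu\times\mu)(D)=0$, because $\pi_*\mu$ has no atoms. This is the desired contradiction.
\end{proof}

\section{Simple equivalence relations of every cost}\label{sec:proof}

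\begin{proof}[Proof of Theorem \ref{thm:main}]
Say that a relation has {\bf type} $(\beta_1,\Cost-1)$. By Lemma \ref{lem:basic}(2) and (C3), the set of types of strongly simple relations is closed under multiplication by positive reals. (Take the product with the full relation on a finite set, then restrict.)

Apply Lemma \ref{lem:cost} and Proposition \ref{prop:kill} with $|L|=2$ and $Y$ an irrational rotation. This gives a strongly simple relation of type $(1,1)$, and so one of type $(s,s)$ for every $0<s<\infty$. Apply them instead with $L=\{a\}$, $n=100$ and $Y$ a point. Together with Theorem \ref{thm:OA}, this gives a strongly simple relation of type $(0,s)$ for every $0<s<\infty$.

Identify $(X,\mu)$ with $(P,\mu)$. By Theorem \ref{thm:embed} there is a strongly simple relation $\cT_1$ of type $(0,0)$ that contains both $\cR$ and the orbit relation of $\Lambda$. Choose at most countably many strongly simple relations $\cT_2,\cT_3,\ldots$, of types $(s,s)$ or $(0,s)$, whose types add up to $(\beta,C-1)$. If $C=1+\beta$, only types $(s,s)$ are needed.

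Let $\cS$ be the join provided by Corollary \ref{cor:sum}. It contains $\cR$ and satisfies (1). It satisfies (2) by Lemma \ref{lem:basic}(1), (3) by Proposition \ref{prop:normal}, and (4) by Lemma \ref{lem:basic}(4). Finally, an ergodic subrelation is not finite, and it is given by a partition only if it equals $\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotients}]
Let $\cH$ be the relation of agreeing in all but finitely many coordinates on $\{0,1\}^{Q\times\N}$. The group $Q$ acts on this space by permuting coordinates, and it acts by automorphisms of $\cH$. Let $\cT$ be generated by $\cH$ and $Q$. It has cost one by (C4). For $g\ne e$, almost no $x$ is $\cH$-related to $gx$. So there is a cocycle $q:\cT\to Q$ with kernel $\cH$ and $q(gx,x)=g$.

Add $\cT$, with its subrelation $\cH$, to the list used in the previous proof. Corollary \ref{cor:sum} gives a relation $\cS=\cS_0\vee\cT$ of type $(\beta,C-1)$. Here $\cS_0\supset\cR$ is strongly simple and is free from $\cT$ over $\cH$. Extend $q$ to $\cS$ by making it trivial on $\cS_0$. If $\rho:Q\to K$ is a surjective homomorphism, then $\rho\circ q$ has ergodic kernel and takes every value on a set of positive measure. By \cite[Lemma 6.1]{Bo17}, $K$ is a quotient of $\cS$.

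Conversely, let $\cN$ be an ergodic normal subrelation and let $c:\cS\to K=\cS/\cN$ be the quotient cocycle. It is cohomologous to a cocycle $c'$ that is trivial on $\cS_0$. For $g\in Q$, the function $c'(gx,x)$ is $\cH$-invariant, so it is a constant $\rho(g)$. Then $\rho:Q\to K$ is a homomorphism and
$$c(x,y)=f(x)\,\rho(q(x,y))\,f(y)^{-1}$$
for some $f:X\to K$. After conjugating $\rho$, we may assume that $f=e$ on a set $E$ of positive measure. Almost every $\cN$-class meets $E$, and $c(x,y)$ depends only on the $\cN$-classes of $x$ and $y$. So $c$ takes its values in $\rho(Q)$, which means that $K=\rho(Q)$.
\end{proof}

\end{document}
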